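\documentclass[a4paper]{amsart}
\usepackage{fullpage,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{reminder}[theorem]{Reminder}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\T}{\mathbb T}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cl}{\mathbf c}
\newcommand{\RR}{\mathcal R}
\newcommand{\Hm}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\ind}{index}
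\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Rea}{Re}

\begin{document}

\title{The critical Sobolev exponent for Lipschitz rigidity of scalar curvature on singular manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Llarull's rigidity theorem for Lipschitz comparison maps and bounded, possibly discontinuous metrics of class $W^{1,p}$ on spin manifolds of dimension $n\ge3$, for all $p>3-\frac2n$. In particular, $W^{1,3}$ suffices in every dimension. The manifold may also have singularities of vanishing $p$-capacity, such as cone points with arbitrary links or closed sets of Hausdorff codimension greater than $3-\frac2n$.

The exponent cannot be lowered. For every $2\le p<3-\frac2n$ we construct a bounded $W^{1,p}$-metric on the $n$-torus, smooth outside a Cantor set, whose distributional scalar curvature is uniformly positive and which violates Llarull's theorem.
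\end{abstract}

\keywords{Scalar curvature, Lipschitz maps, low regularity metrics, Dirac operators, self-adjointness, capacity}
\subjclass[2020]{Primary: 53C23, 53C24; Secondary: 30C65, 53C27, 58J20}

\maketitle
\tableofcontents

\section{Introduction and summary}

How rough can a metric become before a lower scalar curvature bound stops restricting its size? We answer this question, up to one borderline exponent, for the following theorem. Let $(\Sp^n,g_0)$ be the unit sphere. A locally Lipschitz map $f$ is called \emph{area non-increasing} if $|\Lambda^2df|\le1$ almost everywhere.

\begin{theorem}[Llarull \cite{Lla}]
Let $(M,g)$ be a smooth closed connected spin manifold of dimension $n\ge3$ with $\scal_g\ge n(n-1)$. Every smooth area non-increasing map $M\to\Sp^n$ of non-zero degree is an isometry.
\end{theorem}

Cecchini, Hanke and Schick \cite{CHS} extended this, for even $n$, to Lipschitz maps and $W^{1,p}$-metrics with $p>n$. Lee--Tam \cite{LT} and, for smooth metrics, B\"ar \cite{Bar} treated $1$-Lipschitz maps in all dimensions. Our starting point is the following work of Cecchini, Hanke, Schick and Sch\"onlinner.

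\begin{theorem}[{\cite[Corollary 1.4, Theorems 1.5 and 1.8]{CHSS}}]\label{thm:source}
Let $n\ge3$. Let $N$ be a connected spin $n$-manifold with a metric satisfying $\scal\ge n(n-1)$, and let $f\colon N\to\Sp^n$ be an area non-increasing Lipschitz map of non-zero degree.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $N$ is closed and the metric is of class $W^{1,p}$, $p>n$, then $f$ is a metric isometry.
\item If $n$ is even and $N$ is a smooth compact manifold with cone-like singularities, then $f$ is an isometry onto a finitely punctured sphere.
\end{enumerate}
\end{theorem}

For odd $n$, their purely spinorial proof of (i) needs $p>n+1$, and the remaining range relies on \cite{LT}. The closest further results are the following.

\begin{enumerate}[label=$\triangleright$]
\item Sch\"onlinner \cite{Sch} treated cone-like singularities in odd dimensions.
\item Following Chu--Lee--Zhu \cite{CLZ} and Wang--Xie \cite{WX}, Wang, Wang and Xie \cite{WWX} proved Llarull's theorem for $L^\infty$-metrics and Lipschitz maps that are smooth outside a finite Lipschitz simplicial complex of codimension at least $3$. Their paper also lists other work on conical metrics, including that of Jovanovic and Wang.
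\item Bi and Zhu \cite{BZ} obtained obstructions to positive scalar curvature on enlargeable spaces whose singular set has Assouad codimension greater than $3-\frac2n$. For a positive mass theorem with small singular sets see Khuri--Wang--Wang \cite{KWW}.
\item For metrics that are rough everywhere, Lee, Litzinger and Simon \cite{LLS} proved torus rigidity and the positive mass theorem in $L^\infty\cap W^{1,n}$. Their proof uses smoothing with the same curvature bound, which is in general impossible for $p<n$ by examples of Cecchini--Frenck--Zeidler \cite{CFZ}. In dimension three, LeFloch \cite{LeF} proved a positive mass theorem for $W^{1,2}$-metrics under an additional small multiplier or Dini condition.
\end{enumerate}

\begin{reminder}\label{rem:defs}
Let $p\ge2$. By a \emph{$W^{1,p}$-metric} we mean a measurable metric $g$ of class $W^{1,p}_\loc$ which on each compact set is uniformly equivalent to a smooth metric. Continuity is not assumed. We put
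\[
d_g(x,y)=\sup\{u(x)-u(y): u\text{ locally Lipschitz},\ |du|_g\le1\text{ a.e.}\}.
\]
For continuous $g$ this is the path metric.

In a chart, the scalar curvature of a smooth metric has the form
\begin{equation}\label{eq:scal}
\scal_g=\partial\big(a(g)\partial g\big)+Q(g,\partial g),
\end{equation}
where $a$ and $Q$ are smooth and $Q$ is quadratic in $\partial g$. Integrating the first term by parts against $u\sqrt{\det g}$ defines $\langle\!\langle\scal_g,u\rangle\!\rangle$ for every $W^{1,2}$-metric and every compactly supported $u\in W^{1,2}\cap L^\infty$. This is the distribution of Lee--LeFloch \cite{LL}; the class of metrics goes back to Geroch--Traschen \cite{GT}. We write $\scal_g\ge\kappa$ if $\langle\!\langle\scal_g,u\rangle\!\rangle\ge\kappa\int u\,d\mu_g$ for all smooth compactly supported $u\ge0$.

A sequence converges \emph{boundedly in $W^{1,p}$} if it converges in $W^{1,p}_\loc$ and almost everywhere, with locally uniform bounds. For metrics we also require such bounds on the inverses. Mollification yields approximations of this kind. The pairing above is continuous when $g$ and $u$ converge boundedly in $W^{1,2}$, with $u$ supported in a fixed compact set. In particular, curvature bounds extend to non-negative compactly supported $u\in W^{1,2}\cap L^\infty$.
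\end{reminder}

Throughout the paper $n\ge3$ and
\[
p_n:=3-\tfrac2n .
\]

\begin{theorem}\label{thm:closed}
Let $M$ be a closed connected spin $n$-manifold, let $p>p_n$, and let $g$ be a $W^{1,p}$-metric with $\scal_g\ge n(n-1)$. Let $f\colon M\to\Sp^n$ be an area non-increasing Lipschitz map of non-zero degree. Then $f$ is a bi-Lipschitz homeomorphism and $f^*g_0=g$ almost everywhere. In particular, $f\colon(M,d_g)\to\Sp^n$ is a metric isometry.
\end{theorem}

\begin{theorem}\label{thm:sharp}
For every $2\le p<p_n$ there is a $W^{1,p}$-metric $g$ on the torus $\T^n$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\scal_g\ge n(n-1)$ on all of $\T^n$ in the distributional sense;
\item $g$ is smooth outside a Cantor set of Hausdorff dimension less than $n-p$;
\item there is a smooth map $f\colon\T^n\to\Sp^n$ of degree one with $|df|_g\le\frac12$.
\end{enumerate}
\end{theorem}

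So the critical exponent for Llarull's theorem is $3-\frac2n$ rather than $n$. Theorem \ref{thm:sharp} also shows that the Geroch conjecture is false in the Geroch--Traschen class.

We obtain Theorem \ref{thm:closed} from a statement about open manifolds, viewed as regular parts of singular spaces.

\begin{definition}\label{def:negl}
A manifold $N$ without boundary with a $W^{1,2}$-metric $g$ has \emph{$p$-negligible singularities} if
\begin{enumerate}[label=\textup{(\alph*)}]
\item for each compact $K\subset N$ there are functions $\chi\in\Lip_c(N,[0,1])$ with $\chi|_K=1$ and $\|d\chi\|_{L^p}$ arbitrarily small;
\item the volume is finite, and the completion $W^{1,2}_0(N,g)$ of $\Lip_c(N)$ embeds compactly into $L^2(N,g)$.
\end{enumerate}
\end{definition}

Closed manifolds have these properties. The \emph{limit set} of a continuous map $f\colon N\to\Sp^n$ is $L(f)=\bigcap_K\overline{f(N\setminus K)}$, where $K$ runs over the compact subsets of $N$. Over $\Sp^n\setminus L(f)$ the map is proper, so for oriented $N$ it has a locally constant degree $\deg(f,y)$ there. We say that $f$ has \emph{non-zero degree} if $\deg(f,y)\ne0$ for some $y\notin L(f)$.

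\begin{theorem}\label{thm:main}
Let $p>p_n$. Let $N$ be a connected spin $n$-manifold with a $W^{1,p}$-metric $g$ that has $p$-negligible singularities and satisfies $\scal_g\ge n(n-1)$. Let $f\colon N\to\Sp^n$ be locally Lipschitz, area non-increasing and of non-zero degree, with $|df|_g\in L^\infty$.

Then $\Hm^{n-2}(L(f))=0$, the map $f$ is a locally bi-Lipschitz homeomorphism onto $\Sp^n\setminus L(f)$, and $f^*g_0=g$ almost everywhere. In particular, $f$ carries $d_g$ to the round distance.
\end{theorem}

\begin{corollary}\label{cor}
Let $p>p_n$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item In Theorem \ref{thm:main}, the assumption of $p$-negligible singularities can be replaced by the following one. Outside a compact set, $N$ is $(0,1)\times Y$ for a closed manifold $Y$, with $r\to0$ at infinity, and there $g$ is uniformly equivalent to $dr^2+r^2g_Y$. In this case $L(f)$ is finite.
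\item Let $M$ be a closed connected oriented $n$-manifold, and let $\Sigma\subset M$ be closed with $\dim_{\Hm}\Sigma<n-3+\frac2n$ and $M\setminus\Sigma$ spin. Let $g$ be uniformly equivalent to a smooth metric on $M$, and assume that on $M\setminus\Sigma$ it is a $W^{1,p}$-metric with $\scal_g\ge n(n-1)$. Then every area non-increasing Lipschitz map $M\to\Sp^n$ of non-zero degree is a metric isometry.
\end{enumerate}
\end{corollary}

Part (i) contains Theorem \ref{thm:source}(ii) and its odd-dimensional counterpart. It needs neither smoothness nor an asymptotic cone metric. Part (ii) contains the Llarull theorem of \cite{WWX} and imposes no structure on $\Sigma$. By Theorem \ref{thm:sharp}, its dimension bound cannot be raised.

Theorem \ref{thm:main} fails for $p=p_n$, see Remark \ref{rem:endpoint}. For \emph{closed} manifolds, the single exponent $p=p_n$ is not decided here. We also keep the spin condition, which Wang--Wang--Xie--Zhu \cite{WWXZ} removed for smooth distance non-increasing maps.

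The argument is organized as follows. For $p<n$ the usual elliptic theory is unavailable: the principal symbol is discontinuous, and the connection form does not map $W^{1,2}$ to $L^2$. In Section \ref{sec:dirac} we show that a lower scalar curvature bound nevertheless makes the Dirac operator essentially self-adjoint. We mollify the metric and add an imaginary potential, which damps spinors where the curvature bound has been lost. The refined Kato inequality then gives uniform estimates precisely when $p>p_n$. This replaces the cone calculus of \cite{CHSS}.

In Section \ref{sec:rigidity} we compute the twisted index by Witten's localization \cite{Wit} at Lebesgue points of the metric, since deformation to a smooth metric is not available. We then show that the comparison map is of class $W^{2,2}_\loc$. As in \cite{CHS}, the final step uses quasiregular maps. Section \ref{sec:example} contains the counterexample.

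\section{Dirac operators of discontinuous metrics}\label{sec:dirac}

\subsection{Definition, domain}

\begin{setup}\label{setup}
Let $X$ be a spin manifold with a $W^{1,2}$-metric $g$. As in \cite{BG} and \cite[Section 4]{CHS}, we identify the spinor bundles of all metrics with the Hermitian spinor bundle $S$ of a smooth background metric. In a local trivialization, Clifford multiplication is a smooth function of $(x,g(x))$. The spinor connection is $\nabla=d+A$, where $A$ is skew-Hermitian and affine in $\partial g$, with coefficients smooth in $(x,g(x))$. Thus $A\in L^2_\loc$. Put $D=\sum e_j\cdot\nabla_{e_j}$ for a $g$-orthonormal frame $(e_j)$. Let $H=H(X)$ be the completion of $C_c^\infty(X,S)$ in the norm $(\|\varphi\|^2+\|\nabla\varphi\|^2)^{1/2}$. Norms without subscript are $L^2$-norms.
\end{setup}

We record four elementary properties.
\begin{enumerate}[label=\textup{(H\arabic*)}]
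\item\label{H1} $H\subset L^2\cap W^{1,1}_\loc$ continuously, because $d\varphi=\nabla\varphi-A\varphi$. For $\varphi\in H$ we have $|\varphi|\in W^{1,2}_0$ and $|d|\varphi||\le|\nabla\varphi|$.
\item\label{H2} Compactly supported sections in $W^{1,2}\cap L^\infty$ belong to $H$, by mollification and dominated convergence. Hence bounded locally Lipschitz functions with bounded differential act on $H$.
\item\label{H3} $D\colon H\to L^2$ is bounded and symmetric. Symmetry on $C_c^\infty$ follows by approximating $g$ boundedly in $W^{1,2}$.
\item\label{H4} If $W^{1,2}_0\subset L^2$ is compact, then so is $H\subset L^2$. Indeed, by \ref{H1} a bounded sequence in $H$ has a subsequence which converges almost everywhere and whose moduli converge in $L^2$.
\end{enumerate}

\begin{theorem}\label{thm:sa}
Let $p_n<p<\infty$ and $\kappa\ge0$. Let $N$ be a spin $n$-manifold with a $W^{1,p}$-metric satisfying $\scal_g\ge-\kappa$ and Definition \ref{def:negl}\textup{(a)}. Then $D$ is self-adjoint with domain $H$.
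\end{theorem}

\subsection{An absorbing potential}

Set $\alpha=2/(p-1)$. The assumption $p>p_n$ is equivalent to
\begin{equation}\label{eq:alpha}
\alpha<\tfrac n{n-1}.
\end{equation}
The next estimate concerns smooth metrics. The point is that its constant does not depend on the metric. We write $t_-=\max\{-t,0\}$.

\begin{lemma}\label{lem:absorb}
Let $h$ be a smooth complete metric on $N$. Let $\chi\in\Lip_c(N,[0,1])$, $L>0$, and
\[
V=|d\chi|+\mathbf 1_{\supp\chi}\,(\scal_h+\kappa)_-^{1/2}.
\]
For each $\eta\in L^2(N,S)$ there is $\varphi\in L^2\cap W^{1,2}_\loc$ with
\[
\big(D_h+i(1+V)\big)\varphi=\eta,\qquad\|\varphi\|\le\|\eta\|,
\]
such that $\psi=\chi\min\{1,L/|\varphi|\}\,\varphi$ satisfies
\[
\|\nabla\psi\|^2\le C(1+\kappa)\|\eta\|^2+CL^\alpha\|\eta\|^{2-\alpha}\|V\|_{L^p}^{p/(p-1)}.
\]
All norms refer to $h$, and $C$ depends only on $n$ and $p$.
\end{lemma}

\begin{proof}
Since $h$ is complete, $D_h$ is essentially self-adjoint \cite{GL}. The function $V$ is bounded, and the imaginary part of $((D_h\pm i(1+V))\varphi,\varphi)$ has modulus $\int(1+V)|\varphi|^2$. So both these operators, which are adjoint to each other, are bounded below and hence invertible. This gives $\varphi$, and with $\rho=|\varphi|$,
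\begin{equation}\label{eq:absorb}
\|\varphi\|\le\|\eta\|,\qquad\int V\rho^2\le\|\eta\|^2 .
\end{equation}

We use the refined Kato inequality (compare \cite{CGH}) in the following form. For each $\lambda>\frac{n-1}n$,
\begin{equation}\label{eq:kato}
|d\rho|^2\le\lambda|\nabla\varphi|^2+C_\lambda|D_h\varphi|^2\quad\text{a.e.}
\end{equation}
To see this, choose $e_1$ in the direction of the gradient of $\rho$. Then
\[
|d\rho|\le|\nabla_{e_1}\varphi|\le|D_h\varphi|+\sqrt{n-1}\,\big(|\nabla\varphi|^2-|\nabla_{e_1}\varphi|^2\big)^{1/2}.
\]
Square the second inequality, apply Young's inequality, and solve for $|\nabla_{e_1}\varphi|^2$. By \eqref{eq:alpha} we can fix $\lambda$ with $\alpha\lambda<1$.

Let $w=\min\{1,L/\rho\}^\alpha$, so that $\rho|dw|\le\alpha w|d\rho|$. The section $\xi=\chi^2w\varphi$ is compactly supported and in $W^{1,2}$. Therefore
\[
(D_h\varphi,D_h\xi)=(\nabla\varphi,\nabla\xi)+\tfrac14(\scal_h\varphi,\xi).
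\]
Pointwise we have
\begin{align*}
\Rea\langle\nabla\varphi,\nabla\xi\rangle&\ge\chi^2w\big(|\nabla\varphi|^2-\alpha|d\rho|^2\big)-2\chi w\rho\,|d\chi|\,|\nabla\varphi|,\\
|D_h\xi|&\le\chi^2w\big(|D_h\varphi|+\alpha|\nabla\varphi|\big)+2\chi w\rho\,|d\chi| .
\end{align*}
Moreover $-\scal_h\le\kappa+V^2$ on $\supp\chi$, and $|d\chi|\le V$. Insert \eqref{eq:kato} and absorb the terms linear in $|\nabla\varphi|$ into $(1-\alpha\lambda)\chi^2w|\nabla\varphi|^2$. Since $w\le1$ and $|D_h\varphi|\le|\eta|+(1+V)\rho$, we obtain
\begin{equation}\label{eq:energy}
\int\chi^2w|\nabla\varphi|^2\le C\int w\big(|D_h\varphi|^2+(\kappa+V^2)\rho^2\big)\le C(1+\kappa)\|\eta\|^2+C\int V^2w\rho^2 .
\end{equation}
Now $w\rho^2\le L^\alpha\rho^{2-\alpha}$ and $1+2/\alpha=p$. H\"older's inequality and \eqref{eq:absorb} give
\[
\int V^2w\rho^2\le L^\alpha\Big(\int V\rho^2\Big)^{1-\alpha/2}\Big(\int V^p\Big)^{\alpha/2}\le L^\alpha\|\eta\|^{2-\alpha}\|V\|_{L^p}^{p/(p-1)} .
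\]
Finally, $|\nabla\psi|\le\min\{1,L/\rho\}(\chi|\nabla\varphi|+V\rho)$, and $\min\{1,L/\rho\}^2\le w$ because $\alpha<2$. The claim follows from \eqref{eq:energy}.
\end{proof}

\subsection{Proof of self-adjointness}

\begin{proof}[Proof of Theorem \ref{thm:sa}]
By \ref{H3} it suffices to show that $D\pm i\colon H\to L^2$ are surjective. We treat $D+i$; the other sign is the same. Let $\|\eta\|=1$.

First fix $\chi\in\Lip_c(N,[0,1])$ and $L>0$. Put $K=\supp\chi$, and let $U$ be the interior of $\{\chi=1\}$. Proposition \ref{prop:smooth} provides smooth complete metrics $g_k$ which converge to $g$ boundedly in $W^{1,p}$ near $K$ and satisfy $(\scal_{g_k}+\kappa)_-\to0$ in $L^{p/2}(K)$. Apply Lemma \ref{lem:absorb} to $g_k$ and $\mathbf 1_K\eta$, obtaining $V_k$, $\varphi_k$ and $\psi_k$. Then $V_k\to|d\chi|$ in $L^p$, and in particular $V_k\to0$ in $L^p(U)$.

The local connection forms $A_k$ converge to $A$ in $L^2$ near $K$, and $|\psi_k|\le L$. So $\psi_k$ is bounded in $W^{1,2}$. After passing to a subsequence, $\varphi_k\rightharpoonup\varphi$ in $L^2(K)$, and $\psi_k\to\psi$ almost everywhere and weakly in $W^{1,2}$. Then $A_k\psi_k\to A\psi$ in $L^2$, hence $\nabla^{g_k}\psi_k\rightharpoonup\nabla\psi$. By \ref{H2}, $\psi\in H$. Extend $\varphi$ by zero. Since $g_k\to g$ boundedly almost everywhere, lower semicontinuity gives, with norms taken for $g$,
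\begin{equation}\label{eq:limit}
\|\varphi\|,\|\psi\|\le1,\qquad\|\nabla\psi\|^2\le C(1+\kappa)+CL^\alpha\|d\chi\|_{L^p}^{p/(p-1)},\qquad\int_U|\varphi-\psi|\le\frac1L .
\end{equation}
The last bound holds because $|\varphi_k-\psi_k|\le|\varphi_k|^2/L$ on $U$. For $\zeta\in C_c^\infty(U,S)$ we have $D_{g_k}\zeta\to D\zeta$ and $V_k\zeta\to0$ in $L^2$. Hence
\begin{equation}\label{eq:weak}
(\varphi,(D-i)\zeta)=(\eta,\zeta).
\end{equation}

Now let $L_j\to\infty$. By Definition \ref{def:negl}(a) we can choose $\chi_j$ such that the sets $U_j$ eventually contain any given compact set and $L_j^\alpha\|d\chi_j\|_{L^p}^{p/(p-1)}\le1$. By \eqref{eq:limit}, a subsequence of the resulting sections $\psi^j$ converges weakly in $H$ to some $\psi$, and the corresponding $\varphi^j$ converge weakly in $L^2$ to the same limit. So \eqref{eq:weak} holds for $\psi\in H$ and all $\zeta\in C_c^\infty(N,S)$. This means $(D+i)\psi=\eta$.
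\end{proof}

\subsection{Integral Schr\"odinger--Lichnerowicz inequality}

We work in Setup \ref{setup}. Let $m\ge\dim X$ be even. Let $W$, of dimension $2^{m/2}$, be an irreducible Clifford module for $\R^{m+1}$, with Hermitian generators satisfying $\cl(v)^2=|v|^2$. For a locally Lipschitz map $F\colon X\to\Sp^m$ with bounded differential, put $\epsilon=\cl(F)$. On $S\otimes W$ define
\[
\nabla^F=\nabla+\tfrac12\epsilon\,d\epsilon,\qquad D_F=\sum_je_j\cdot\nabla^F_{e_j},\qquad\RR^F=\tfrac14\sum_{j<k}e_je_k\otimes[d\epsilon(e_j),d\epsilon(e_k)].
\]
The connection $d+\frac12\epsilon\,d\epsilon$ is the pull-back of the spinor connection of $\Sp^m$, written in a global trivialization. It is metric, it makes $\epsilon$ parallel, and its curvature is $\frac14d\epsilon\wedge d\epsilon$. The operator $D_F$ is a bounded symmetric perturbation of $D\otimes1$.

Choose orthonormal vectors $e_j$ and $v_j$ with $dF(e_j)=\mu_jv_j$ and $\mu_j\ge0$, and put $u_j=e_j\otimes\cl(v_j)$. The $u_j$ are commuting skew-Hermitian endomorphisms with $u_j^2=-1$. If $\dim X=n$, then
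\begin{equation}\label{eq:curv}
\tfrac{n(n-1)}4+\RR^F=\tfrac12\sum_{j<k}\big(1+\mu_j\mu_k\,u_ju_k\big).
\end{equation}
Each $u_ju_k$ is a Hermitian involution. So every summand is non-negative if $F$ is area non-increasing.

\begin{lemma}\label{lem:SL}
If $\scal_g\ge\kappa$, then for all $\varphi\in H\otimes W$,
\[
\|D_F\varphi\|^2\ge\|\nabla^F\varphi\|^2+\tfrac\kappa4\|\varphi\|^2+(\RR^F\varphi,\varphi).
\]
In particular, $\|D\varphi\|\ge\|\nabla\varphi\|$ on $H$ if $\scal_g\ge0$.
\end{lemma}

\begin{proof}
Let $\varphi$ be smooth and compactly supported. Approximate $g$ boundedly in $W^{1,2}$ by smooth metrics. Approximate $F$ locally uniformly by smooth maps whose differentials converge boundedly almost everywhere. In the classical Schr\"odinger--Lichnerowicz formula every term converges, and the scalar curvature term tends to $\frac14\langle\!\langle\scal_g,|\varphi|^2\rangle\!\rangle\ge\frac\kappa4\|\varphi\|^2$. Both sides of the resulting inequality are continuous on $H\otimes W$. For the last claim take $F$ constant.
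\end{proof}

\section{Lipschitz rigidity for manifolds with negligible singularities}\label{sec:rigidity}

\subsection{Index formula}

If $\dim X=m$, let $\tau$ be the chirality involution of $S$. Then $\Gamma=\tau\otimes\epsilon$ preserves $H\otimes W$ and anticommutes with $D_F$. Let $D_F^+$ be the restriction of $D_F$ to the $+1$-eigenspace of $\Gamma$.

\begin{proposition}\label{prop:index}
In Setup \ref{setup}, let $\dim X=m$ be even and $\scal_g\ge0$. Assume that $D$ is self-adjoint on $H$ and that $H\subset L^2$ is compact. Let $F\colon X\to\Sp^m$ be locally Lipschitz with bounded differential, and let $y\notin L(F)$. Then
\[
\ind D_F^+=\pm2\deg(F,y).
\]
\end{proposition}

\begin{proof}
\emph{Deformation.} Call $x\in X$ good if $F$ is differentiable at $x$ with invertible differential and $x$ is a Lebesgue point of $g$ and of $|\partial g|^2$. By Rademacher's theorem and the area formula, almost every point of $\Sp^m$ has only good preimages. Choose two such points $y_1\ne y_2$ in the component of $y$ in $\Sp^m\setminus L(F)$. Their preimages are compact and discrete, hence finite.

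Transporting the gradient of a height function by a diffeomorphism gives a smooth vector field $Y$ on $\Sp^m$ whose only zeros are $y_1$ and $y_2$. Both are non-degenerate, and of index $+1$ since $m$ is even. Let $x_\nu$ be the zeros of $Y\circ F$, and let $\Lambda_\nu=d_{x_\nu}(Y\circ F)$. Then
\begin{equation}\label{eq:deg}
\sum_\nu\sign\det\Lambda_\nu=2\deg(F,y).
\end{equation}
Near each $x_\nu$ choose oriented coordinates with $x_\nu=0$ and $g_{jk}(0)=\delta_{jk}$. There is $c>0$ such that $|Y\circ F|\ge c|x|$ on small coordinate balls and, because $y_1,y_2\notin L(F)$, such that $|Y\circ F|\ge c$ outside them.

The Hermitian endomorphism $\sigma=\tau\otimes\cl(Y\circ F)$ anticommutes with $\Gamma$ and with Clifford multiplication on $S$, and $\nabla^F\sigma$ is bounded. So $B_t=D_F+t\sigma$ is odd and self-adjoint with compact resolvent, and $\ind B_t^+=\ind D_F^+$. The anticommutator of $D_F$ and $\sigma$ is bounded. By Lemma \ref{lem:SL}, for $t\ge1$,
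\begin{equation}\label{eq:Bt}
\|B_t\varphi\|^2\ge\tfrac12\|\nabla\varphi\|^2+t^2\|\sigma\varphi\|^2-Ct\|\varphi\|^2 .
\end{equation}

\emph{The local model.} Near $x_\nu$ rescale sections by $\varphi^{(t)}(z)=t^{-m/4}\varphi(z/\sqrt t)$. Since $x_\nu$ is good, the rescaled metric converges boundedly in measure to the Euclidean one, and $t^{-1/2}A(z/\sqrt t)\to0$ in $L^2_\loc$. Also $\sqrt t\,\sigma(z/\sqrt t)\to\tau\otimes\cl(\Lambda_\nu z)$ locally uniformly. If $\zeta\in C_c^\infty(\R^m)$ is a spinor and $\zeta_t$ is defined by $(\zeta_t)^{(t)}=\zeta$, it follows that
\begin{equation}\label{eq:conv}
t^{-1/2}(B_t\zeta_t)^{(t)}\to B^\nu\zeta\quad\text{in }L^2,\qquad B^\nu=\sum_je_j\partial_j+\tau\otimes\cl(\Lambda_\nu z).
\end{equation}
In oriented singular value coordinates, $\Lambda_\nu e_j=\lambda_jv_j$ with $\lambda_j>0$, and
\[
(B^\nu)^2=\sum_j\big(-\partial_j^2+\lambda_j^2z_j^2+\lambda_jK_j\big),\qquad K_j=e_j\tau\otimes\cl(v_j).
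\]
The $K_j$ are commuting Hermitian involutions on a space of dimension $2^m$. Conjugation by $e_j$ changes the sign of $K_j$ and of no other $K_k$. So all joint eigenspaces are lines. Hence the $L^2$-kernel of $B^\nu$ is one-dimensional, spanned by a Gaussian times the joint $(-1)$-eigenvector. Furthermore $K_1\cdots K_m=\pm\sign(\det\Lambda_\nu)\,\Gamma(x_\nu)$, with a sign independent of $\nu$. Let $k^\pm$ be the number of $\nu$ for which the kernel has chirality $\pm$. By \eqref{eq:deg}, $k^+-k^-=\pm2\deg(F,y)$.

\emph{Counting small eigenvalues.} Let $E_1^\pm(t)\le E_2^\pm(t)\le\cdots$ be the eigenvalues of $B_t^2/t$ on the $\pm1$-eigenspace of $\Gamma$. Cut off the model kernel elements at a large radius, transplant them by $\zeta\mapsto\zeta_t$, and apply $\frac12(1\pm\Gamma)$. The resulting sections have disjoint supports. By \eqref{eq:conv} and the min-max principle, $E_l^\pm(t)\to0$ for $l\le k^\pm$.

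Suppose that $E^\pm_{k^\pm+1}(t)\to0$ along a sequence $t\to\infty$. Consider $k^\pm+1$ orthonormal eigensections $\varphi$ with $\|B_t\varphi\|^2=o(t)$. By \eqref{eq:Bt}, $\|\nabla\varphi\|^2\le Ct$ and $\|\sigma\varphi\|^2\le C/t$. So the mass of $\varphi$ outside the balls $\{|x|\le R/\sqrt t\}$ is at most $C/R^2+C/t$. The rescaled sections $\varphi^{(t)}$ are bounded in $W^{1,1}_\loc$, and their moduli are bounded in $W^{1,2}_\loc$. As in \ref{H4}, a subsequence converges in $L^2_\loc$, and no mass is lost in the limit. By \eqref{eq:conv} and the symmetry of $B_t$, the limits are weak $L^2$-solutions of $B^\nu\varphi=0$. This yields $k^\pm+1$ orthonormal vectors of chirality $\pm$ in $\bigoplus_\nu\ker B^\nu$, which is impossible.

So for some $c'>0$ and all large $t$, the operator $B_t^2/t$ has exactly $k^\pm$ eigenvalues of chirality $\pm$ in $[0,c']$. As $B_t$ pairs the non-zero eigenvalues, $\ind B_t^+=k^+-k^-$.
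\end{proof}

\subsection{A parallel spinor}

From here on we assume the hypotheses of Theorem \ref{thm:main}, and fix $y\notin L(f)$ with $\deg(f,y)\neq0$. Since the volume is finite, we may decrease $p$ and assume $p_n<p<3$. By Theorem \ref{thm:sa} and \ref{H4}, $D$ is self-adjoint on $H$ with compact resolvent.

Let $m\in\{n,n+1\}$ be even. If $m=n+1$, regard $\Sp^n$ as the equator of $\Sp^m$. For area non-increasing $F\colon N\to\Sp^m$ with bounded differential, \eqref{eq:curv} shows that
\[
q_F(\varphi)=\|\nabla^F\varphi\|^2+\big((\tfrac{n(n-1)}4+\RR^F)\varphi,\varphi\big)
\]
is a sum of two non-negative terms.

\begin{proposition}\label{prop:parallel}
There is $0\ne\varphi\in H\otimes W$ with $q_f(\varphi)=0$.
\end{proposition}

\begin{proof}
For even $n$, Proposition \ref{prop:index} gives $0\neq\varphi\in\ker D_f$, and Lemma \ref{lem:SL} gives $q_f(\varphi)=0$.

For odd $n$ we use Llarull's product with a long circle \cite{Lla}. Let $X=N\times\R/2\pi\Z$ with the metric $g+R^2d\theta^2$, $R\ge1$. By Fubini's theorem its scalar curvature is at least $n(n-1)$. Its spinor bundle is $S\otimes\mathbb C^2$, and its Dirac operator is $D_X=D\otimes\tau_1+R^{-1}\partial_\theta\otimes i\tau_2$, with Pauli matrices $\tau_1,\tau_2$. Products of eigenspinors of $D$ with Fourier modes lie in $H(X)$. They yield a complete system of eigenspinors of $D_X$, with eigenvalues tending to infinity in modulus. By Lemma \ref{lem:SL}, the symmetric operator $D_X$ is closed on $H(X)$. So it is self-adjoint there, and $H(X)\subset L^2$ is compact.

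Define $F\colon X\to\Sp^{n+1}$ by $F(x,\theta)=F_\theta(x)$, where
\[
F_\theta(x)=\begin{cases}(\sin\theta\,f(x),\cos\theta),&0\le\theta\le\pi,\\(\sin\theta\;y,\cos\theta),&\pi\le\theta\le2\pi.\end{cases}
\]
Then $(y,0)\notin L(F)$, and the degree there is $\pm\deg(f,y)$. By Proposition \ref{prop:index}, $D_F$ has a non-zero harmonic spinor $\Phi$. The derivative of $F$ in the unit circle direction has length $1/R$, so $\RR^F=\RR^{F_\theta}+O(1/R)$. Lemma \ref{lem:SL} gives
\[
\int_0^{2\pi}q_{F_\theta}(\Phi(\cdot,\theta))\,d\theta\le\frac CR\int_0^{2\pi}\|\Phi(\cdot,\theta)\|^2\,d\theta,
\]
where $q_{F_\theta}$ is summed over the two components and $C$ is independent of $R$. Hence there are $\theta_R$ and $\varphi_R\in H\otimes W$ with $\|\varphi_R\|=1$ and $q_{F_{\theta_R}}(\varphi_R)\le C/R$.

Along a sequence $R\to\infty$ we have $\theta_R\to\theta$, and $\varphi_R\to\varphi$ weakly in $H\otimes W$ and strongly in $L^2$. Both $F_\theta$ and $dF_\theta$ depend continuously on $\theta$ in $L^\infty$. Thus $\|\varphi\|=1$ and $q_{F_\theta}(\varphi)=0$. We have $|\Lambda^2dF_\theta|\le\max\{\sin\theta,0\}^2$, so \eqref{eq:curv} is positive definite unless $\theta=\pi/2$. Therefore $F_\theta=f$.
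\end{proof}

\subsection{From area contracting maps to local isometries}

\begin{proposition}\label{prop:local}
We have $f^*g_0=g$ almost everywhere and $f\in W^{2,2}_\loc$. After possibly reversing the orientation of $N$, the map $f$ is an orientation preserving, locally bi-Lipschitz local homeomorphism.
\end{proposition}

\begin{proof}
Let $\varphi$ be as in Proposition \ref{prop:parallel}. Since $\nabla^f\varphi=0$ and $\nabla^f$ is metric, $|\varphi|$ is a positive constant, say $1$. Consequently $d\varphi=-(A+\frac12\epsilon\,d\epsilon)\varphi\in L^2_\loc$, and $\varphi\in W^{1,2}_\loc\cap L^\infty$.

Each summand in \eqref{eq:curv} annihilates $\varphi$ almost everywhere. So $\mu_j\mu_k=1$ and $u_ju_k\varphi=-\varphi$ for $j\ne k$. As $n\ge3$, all $\mu_j$ equal $1$, that is, $f^*g_0=g$. Moreover $u_j\varphi$ is independent of $j$, and hence equals the bounded measurable section $\varphi'=\frac1n\sum_je_j\cdot d\epsilon(e_j)\varphi$. It follows that $d\epsilon(e_j)\varphi=-e_j\cdot\varphi'$. In coordinates, with $c_j\in W^{1,2}_\loc\cap L^\infty_\loc$ denoting Clifford multiplication by $\partial_j$, this reads
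\begin{equation}\label{eq:phi'}
(\partial_j\epsilon)\varphi=-c_j\varphi'.
\end{equation}
The second derivatives of $\epsilon$ cancel in the exterior derivative of \eqref{eq:phi'}, as one checks by mollifying $\epsilon$. Thus
\[
\partial_k(c_j\varphi')-\partial_j(c_k\varphi')=(\partial_k\epsilon)\partial_j\varphi-(\partial_j\epsilon)\partial_k\varphi\in L^2_\loc .
\]
Since $\varphi'$ is bounded, its distributional derivatives act on compactly supported functions in $W^{1,2}\cap L^\infty$. These functions form an algebra, so the derivatives can be multiplied by $c_j$ and the Leibniz rule holds. We obtain
\begin{equation}\label{eq:T}
c_j\partial_k\varphi'-c_k\partial_j\varphi'\in L^2_\loc\qquad\text{for all }j,k.
\end{equation}
The pointwise linear map $T\colon(\xi_k)_k\mapsto(c_j\xi_k-c_k\xi_j)_{j,k}$ is injective. Indeed, in an orthonormal basis, $e_j\xi_k=e_k\xi_j$ implies $e_k\xi_k=-e_j\xi_j$ for $j\ne k$, and three distinct indices force $\xi=0$. The left inverse $(T^*T)^{-1}T^*$ is a smooth function of $(x,g(x))$, so its entries are locally in $W^{1,2}\cap L^\infty$. Applying it to \eqref{eq:T} gives $\varphi'\in W^{1,2}_\loc$.

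For $v\in\R^{m+1}$, \eqref{eq:phi'} now yields
\[
\langle\partial_jf,v\rangle=\Rea\langle\cl(\partial_jf)\varphi,\cl(v)\varphi\rangle=-\Rea\langle c_j\varphi',\cl(v)\varphi\rangle\in W^{1,2}_\loc .
\]
So $f\in W^{2,2}_\loc$. The Jacobian of $f$ with respect to $g$ and $g_0$ lies in $W^{1,2}_\loc$ and takes only the values $\pm1$. It is therefore constant, and we may assume it is $1$.

Heinonen and Kilpel\"ainen \cite{HK} proved the following: a Lipschitz map from a domain in $\R^n$ to $\R^n$ which lies in $W^{2,2}_\loc$, and whose Jacobian is almost everywhere bounded below by a positive constant, is a local homeomorphism. This applies to $f$ in charts. Locally, $f$ is then quasiconformal. So its local inverses are in $W^{1,n}_\loc$ with differential $(df)^{-1}$, see \cite{Vai}. This differential is locally bounded, hence the local inverses are locally Lipschitz.
\end{proof}

\subsection{Proof of Theorems \ref{thm:closed} and \ref{thm:main}}

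We use two standard facts. First, for $1<p<n$, a compact set with $\Hm^{n-p}<\infty$ has zero $p$-capacity, and a set of zero $p$-capacity has $\Hm^s=0$ for all $s>n-p$ \cite[Section 4.7]{EG}. Second, a generic small translation moves a smooth curve off a closed set with $\Hm^{n-1}=0$, and a smooth disc off a closed set with $\Hm^{n-2}=0$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:local}, $\ell=\deg(f,y)$ is positive. The counting function $\nu(z)=\#f^{-1}(z)$ is lower semicontinuous and equals $\ell$ near $y$. Choose $\chi_j\in\Lip_c(N,[0,1])$ which are eventually $1$ on each compact set and satisfy $\|d\chi_j\|_{L^p}\to0$. Put
\[
\nu_j(z)=\sum_{x\in f^{-1}(z)}\chi_j(x).
\]
These are Lipschitz functions on $\Sp^n$ with $\nu_j\le\nu$ and $\nu_j\to\nu$ pointwise. For large $j$ they equal $\ell$ on a fixed neighborhood of $y$. Since $f^*g_0=g$ and the volume is finite, $\|d\nu_j\|_{L^1}\le\|d\chi_j\|_{L^1}\to0$. By the Poincar\'e inequality, $\nu=\ell$ almost everywhere. By semicontinuity, $\nu\le\ell$ everywhere.

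It follows that $\|d\nu_j\|_{L^p}^p\le\ell^{p-1}\|d\chi_j\|_{L^p}^p\to0$, so $\ell-\nu_j\to0$ in $W^{1,p}(\Sp^n)$. These functions are at least $1$ on the closed set $Z=\{\nu<\ell\}$. Thus $Z$ has zero $p$-capacity, and $\Hm^{n-2}(Z)=0$ because $p>2$. Consequently $\Sp^n\setminus Z$ is simply connected, and its path metric is the round distance.

The closed set $f^{-1}(Z)$ is also $\Hm^{n-2}$-null, so $N\setminus f^{-1}(Z)$ is connected. Over $\Sp^n\setminus Z$ the local homeomorphism $f$ has fibres of constant cardinality $\ell$, so it is a covering. Hence $\ell=1$, and $f$ is a homeomorphism onto $\Sp^n\setminus Z$. As $Z$ is nowhere dense, $Z=L(f)$. Finally, $f$ is locally bi-Lipschitz with $f^*g_0=g$, so it identifies the classes of functions that define the two distances.
\end{proof}

Theorem \ref{thm:closed} is the case of compact $N$, where $L(f)=\emptyset$.

\begin{proof}[Proof of Corollary \ref{cor}]
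(i) Assume $p<3$, as we may. Linear cut-offs between $r=\eps$ and $r=2\eps$ satisfy $\|d\chi\|_{L^p}^p\le C\eps^{n-p}$. Hardy's inequality in $r$ gives $\int_{\{r<\eps\}}u^2\le C\eps^2\|u\|_{W^{1,2}}^2$ for $u\in\Lip_c(N)$. Together with the local Rellich theorem this proves Definition \ref{def:negl}(b). Since $|df|$ is bounded, $f$ has a limit along each of the finitely many ends.

(ii) Decrease $p$ so that $p_n<p<\min\{3,n-\dim_{\Hm}\Sigma\}$. Then $\Sigma$ has zero $p$-capacity, and $N=M\setminus\Sigma$ is connected and satisfies Definition \ref{def:negl}(a). Condition (b) follows from the Rellich theorem on $M$. The limit set of $f|_N$ is the null set $f(\Sigma)$, so $f|_N$ has non-zero degree and Theorem \ref{thm:main} applies. The inverse of $f|_N$ has bounded differential, and the path metric of its domain is the round distance. So it extends to a Lipschitz map $\Sp^n\to M$, which is inverse to $f$ by density. Thus $f$ is bi-Lipschitz with $f^*g_0=g$ almost everywhere.
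\end{proof}

\begin{remark}\label{rem:endpoint}
Theorem \ref{thm:main} is false for $p=p_n$. On $N=(0,2\pi/n)\times\Sp^{n-1}$ consider
\[
g=dr^2+\phi(r)^2g_0,\qquad\phi(r)=R\sin(nr/2)^{2/n}.
\]
Then $\scal_g=n(n-1)+(n-1)(n-2)\phi^{-2}$. The area of a cross section is comparable to $s^{p_n-1}$, where $s$ is the distance to the nearer end. So logarithmic cut-offs and Hardy's inequality show that the singularities are $p_n$-negligible. A fixed rotationally symmetric map $N\to\Sp^n$ of degree one which is locally constant near the ends is strictly area decreasing for large $R$.
\end{remark}

\section{Failure of rigidity below the critical exponent}\label{sec:example}

Singularities of negative mass Schwarzschild type are known to allow positive scalar curvature on tori, see the introduction of \cite{WWX}. Such metrics are not uniformly equivalent to smooth ones. We replace one such singularity by many much smaller copies and iterate. The limit is uniformly equivalent to a flat metric after a change of coordinates.

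\subsection{Model ends}

For smooth $u>0$, the metric $u^{4/(n-2)}\delta$ has positive scalar curvature exactly where $\Delta u<0$. Here $\delta$ is the Euclidean metric and $\Delta=\sum\partial_j^2$. Call a continuous function \emph{strictly superharmonic} if locally $\Delta u\le-c<0$ in the sense of distributions. This property is preserved under taking minima. Put
\[
u_0(x)=1-|x|^{1-n},\qquad\lambda=(10/9)^{1/(n-1)},\qquad r_0=(3/2)^{1/(n-1)}.
\]
Then $\Delta u_0=-(n-1)|x|^{-n-1}$. We say that $u$ has a \emph{model end} $(x_0,r,\beta)$ if
\[
u(x)=\beta\,u_0\big((x-x_0)/r\big)\qquad\text{for }r<|x-x_0|<\lambda r .
\]

\begin{lemma}\label{lem:match}
Let $u$ be strictly superharmonic near $\{1\le|x|\le2\}$, with $|u-u_0|\le\frac1{10}$ on this set. Then $\min\{u,2u_0(\cdot/r_0)\}$ is positive and strictly superharmonic on $\{r_0<|x|\le2\}$. It equals $u$ near $|x|=2$ and has the model end $(0,r_0,2)$.
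\end{lemma}

\begin{proof}
With $\xi=|x|^{1-n}$ we have $u_0=1-\xi$ and $2u_0(\cdot/r_0)=2-3\xi$. On the given set $\xi<\frac23$, so both $u$ and $2-3\xi$ are positive. The difference $(2-3\xi)-u_0=1-2\xi$ is at least $\frac12$ at $|x|=2$. It is less than $-\frac15$ for $\frac35<\xi<\frac23$, that is, for $r_0<|x|<\lambda r_0$.
\end{proof}

\begin{proposition}\label{prop:branch}
There are $c_1,c_2,C>0$, depending only on $n$, with the following property. For all small $t>0$, put $r=c_1t$ and $\beta=c_2t$. Then there are disjoint balls $\bar B(x_i,\lambda r)\subset B(0,\lambda^{1/4})$, $1\le i\le J$, with $2\le J\le Ct^{1-n}$, and a positive strictly superharmonic function $u$ on $\R^n\setminus\bigcup\bar B(x_i,r)$, such that $u=u_0$ for $|x|\ge\lambda^{1/2}$ and $u$ has the model ends $(x_i,r,\beta)$.
\end{proposition}

\begin{proof}
A large constant $K=K(n)$ will be fixed below, and $t$ is small in terms of $K$. Choose a smooth function $\Phi$ with $0\le\Phi''\le1$ and $\Phi(s)=\max\{s,0\}$ for $|s|\ge1$. Choose $q\in C_c^\infty(B(0,\lambda^{1/2}))$ with $q=|x|^2$ on $B(0,\lambda^{1/4})$. The function
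\[
v=Kt+t\,\Phi(u_0/t-K)-tq
\]
extends smoothly over the origin. For small $t$, the layer $\Lambda=\{|u_0-Kt|\le t\}$ lies in $B(0,\lambda^{1/4})$, and $1\le|\nabla u_0|\le n-1$ on $\Lambda$. Hence
\begin{equation}\label{eq:v}
\Delta v\le-2nt+(n-1)^2t^{-1}\mathbf 1_\Lambda\qquad\text{on }B(0,\lambda^{1/4}).
\end{equation}
Outside this ball, $v=u_0-tq$ is strictly superharmonic for small $t$.

Let $x_1,\dots,x_J$ be a maximal $t$-separated subset of the sphere $\{u_0=Kt\}$. Then $2\le J\le Ct^{1-n}$, and the balls $\bar B(x_i,2t)$ cover $\Lambda$. The function $\omega(y)=\max\{|y|^{1-n}-3^{1-n},0\}$ is subharmonic for $y\ne0$, and $\Delta\omega\ge(n-1)2^{-n-1}$ for $0<|y|\le2$. Put $a_0=(n-1)2^{n+1}$ and
\[
\tilde u(x)=v(x)-a_0t\sum_i\omega\big((x-x_i)/t\big).
\]
By \eqref{eq:v}, $\tilde u$ is strictly superharmonic away from the points $x_i$. It equals $u_0$ for $|x|\ge\lambda^{1/2}$.

The balls $B(x_i,3t)$ have bounded overlap, and the balls $B(x_i,t/2)$ are disjoint. So there is $C_0$, depending only on $n$ and not on $K$, such that for small $t$
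\begin{align*}
\big|\tilde u(x_i+ty)/t-K+a_0|y|^{1-n}\big|&\le C_0&&\text{for }0<|y|\le\tfrac12,\\
\tilde u&\ge(K-C_0)t&&\text{outside }\textstyle\bigcup B(x_i,t/2).
\end{align*}
Fix $K\ge10C_0$ so large that $s=(a_0/K)^{1/(n-1)}<\frac14$. Then $\tilde u>0$ outside $\bigcup B(x_i,2st)$, and each function $z\mapsto\tilde u(x_i+stz)/(Kt)$ satisfies the hypotheses of Lemma \ref{lem:match}. Modifying $\tilde u$ as in that lemma gives $u$, with $r=r_0st$ and $\beta=2Kt$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}

Fix $\lambda^{1/2}<b<\lambda$. Let $B=B(0,b)$ and $h_0=u_0^{4/(n-2)}\delta$.

\emph{The building block.} Take $u$ from Proposition \ref{prop:branch}, and let $P=\bar B\setminus\bigcup B(x_i,br)$. The function $u$ is smooth near $\partial P$. We mollify it in the interior and interpolate with $u$ where $u$ is already smooth. This makes $u$ smooth and positive with $\Delta u<0$ on $P$, without changing it near $\partial P$.

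The metric $h=u^{4/(n-2)}\delta$ has positive scalar curvature on $P$ and equals $h_0$ near $\partial B$. Near $|z|=b$, its pull-back under $z\mapsto x_i+rz$ is $\varrho^2h_0$, where
\[
\varrho=r\beta^{2/(n-2)}=c_3\,t^{n/(n-2)} .
\]
Thus $J\varrho^{n-p}\le C't^{\,1-n+n(n-p)/(n-2)}$. The exponent of $t$ is positive exactly when $p<3-\frac2n$. We fix $t$ so small that
\begin{equation}\label{eq:small}
J\varrho^{\,n-p}<1,\qquad\varrho<r<1 .
\end{equation}

Let $T_i(z)=x_i+\varrho z$ and $P'=\bar B\setminus\bigcup T_i(B)$. There is a diffeomorphism $P\to P'$ which is the identity outside the balls $B(x_i,\lambda r)$, is radial inside them, and sends $x_i+rz$ to $x_i+\varrho z$ for $|z|$ near $b$. Let $h'$ be the push-forward of $h$. Near $\partial B$ we have $h'=h_0$ and $T_i^*h'=\varrho^2h_0$.

\emph{Iteration.} For a word $I=(i_1,\dots,i_l)$, $l\ge0$, put $T_I=T_{i_1}\circ\dots\circ T_{i_l}$. The sets $T_I(P')$ tile the complement in $\bar B$ of the Cantor set $\mathcal C=\bigcap_l\bigcup_{|I|=l}T_I(\bar B)$. Define $g$ on these tiles by
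\[
T_I^*g=\varrho^{2|I|}h',\qquad\text{equivalently}\qquad g_{jk}(T_Iz)=h'_{jk}(z).
\]
The pieces fit together smoothly. The second formula shows that $g$ is uniformly equivalent to $\delta$, and that $|\partial g|\le C\varrho^{-l}$ on tiles of level $l$. The first shows that $\scal_g\ge\min_{P'}\scal_{h'}>0$ off $\mathcal C$. By \eqref{eq:small}, $\dim_{\Hm}\mathcal C<n-p$ and
\[
\int_{B\setminus\mathcal C}|\partial g|^p\le C\sum_l(J\varrho^{n-p})^l<\infty .
\]
Rescaled copies of one cut-off function on $P'$ give smooth functions $\chi_l$ which vanish near $\mathcal C$, equal $1$ outside the balls of level $l$, and satisfy $\|d\chi_l\|_{L^p}^p\le C(J\varrho^{n-p})^l\to0$. So $\chi_lg$ is a Cauchy sequence in $W^{1,p}(B)$, and $g\in W^{1,p}(B)$.

\emph{The torus.} On $\R^n/\Z^n$ consider
\[
u(x)=K-\sum_{k\in\Z^n}\max\{|x-k|^{1-n}-n^{1-n},0\}.
\]
Each point has distance less than $n$ from the lattice, so $u$ is strictly superharmonic away from $0$. For $|x|\le\frac12$ we have $u=K-|x|^{1-n}+O(1)$, and elsewhere $u=K+O(1)$, uniformly in $K$. For large $K$, Lemma \ref{lem:match} applies at scale $K^{-1/(n-1)}$. It yields a positive strictly superharmonic function with a model end $(0,r',\beta')$. After smoothing as before, we get a metric of positive scalar curvature on $\T^n\setminus B(0,br')$. In the coordinate $z=x/r'$, it is a constant multiple of $h_0$ near the boundary. We fill in the ball with the same multiple of $g$.

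This gives a $W^{1,p}$-metric on $\T^n$, again called $g$, which is smooth with $\scal_g\ge c>0$ outside a Cantor set of dimension less than $n-p$. For smooth $\zeta\ge0$ we have $\chi_l\zeta\to\zeta$ boundedly in $W^{1,2}$, because $p\ge2$. By Reminder \ref{rem:defs},
\[
\langle\!\langle\scal_g,\zeta\rangle\!\rangle=\lim_{l\to\infty}\int\scal_g\,\chi_l\zeta\,d\mu_g\ge c\int\zeta\,d\mu_g .
\]
Rescale $g$ so that $\scal_g\ge n(n-1)$, and lift it to $\R^n/(k\Z)^n$. The lifts are uniformly equivalent to $\delta$, with constants independent of $k$. These flat tori admit smooth maps of degree one to $\Sp^n$ with differential $O(1/k)$. For large $k$ we obtain (i)--(iii). \qed

\appendix

\section{Smoothing of metrics}

The following is an instance of Friedrichs' commutator argument. For related mollification arguments for continuous metrics of higher Sobolev regularity, see \cite{GrT,Haf}.

\begin{proposition}\label{prop:smooth}
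Let $2\le p<\infty$, let $g$ be a $W^{1,p}$-metric on $N$ with $\scal_g\ge-\kappa$, and let $K\subset N$ be compact. There are smooth complete metrics $g_k$ on $N$ which converge to $g$ boundedly in $W^{1,p}$ near $K$, such that $(\scal_{g_k}+\kappa)_-\to0$ in $L^{p/2}(K)$.
\end{proposition}

\begin{proof}
All norms are taken over suitable compact sets. First work in a chart, and let $\mathfrak s$ be the distribution given by the right side of \eqref{eq:scal}. Testing the curvature bound with $u/\sqrt{\det g}$ shows that $\mathfrak s\ge-\kappa$. Let $k_\eps\ge0$ be a standard mollifier and $g^\eps=k_\eps*g$. Then $g^\eps\to g$ boundedly in $W^{1,p}$, and
\begin{equation}\label{eq:moll}
\|g^\eps-g\|_{L^p}=O(\eps),\qquad\|\partial^2g^\eps\|_{L^p}=o(1/\eps).
\end{equation}
Expanding the right side and using $\int\partial k_\eps=0$, one verifies
\begin{align*}
(\scal_{g^\eps}-k_\eps*\mathfrak s)(x)={}&\big[\partial(a(g^\eps))-k_\eps*\partial(a(g))\big](x)\,\partial g^\eps(x)+\big[Q(g^\eps,\partial g^\eps)-k_\eps*Q(g,\partial g)\big](x)\\
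&+\int\partial k_\eps(x-y)\,\big[a(g^\eps(x))-a(g(y))\big]\,\big[\partial g(y)-\partial g^\eps(x)\big]\,dy .
\end{align*}
The first bracket tends to $0$ in $L^p$, and the second in $L^{p/2}$. By the inequalities of Minkowski and H\"older, the $L^{p/2}$-norm of the integral is at most
\[
\frac C\eps\sup_{|z|\le\eps}\|g^\eps-g(\cdot-z)\|_{L^p}\,\|\partial g(\cdot-z)-\partial g^\eps\|_{L^p}=\frac C\eps\,O(\eps)\,o(1).
\]
Since $k_\eps*\mathfrak s\ge-\kappa$, we conclude that $(\scal_{g^\eps}+\kappa)_-\to0$ in $L^{p/2}$.

Now take a finite partition of unity $(\theta_i)$ near $K$, subordinate to charts. Let $g_i^\eps$ be the mollification in the $i$-th chart, and put $G^\eps=\sum\theta_ig_i^\eps$. In any chart, write $\scal_h=a(h)\partial^2h+\tilde Q(h,\partial h)$ with $\tilde Q$ quadratic in $\partial h$. Because $\sum\theta_i=1$, we have $\partial^2G^\eps-\sum\theta_i\partial^2g_i^\eps\to0$ in $L^p$. The $\tilde Q$-terms of $G^\eps$ and of all $g_i^\eps$ have the same limit in $L^{p/2}$. By \eqref{eq:moll}, $\theta_i\,(a(G^\eps)-a(g_i^\eps))\,\partial^2g_i^\eps\to0$ in $L^{p/2}$. Therefore
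\[
\scal_{G^\eps}-\sum_i\theta_i\scal_{g_i^\eps}\to0\qquad\text{in }L^{p/2}(K).
\]
Choose a sequence $\eps_k\to0$, and interpolate $G^{\eps_k}$ with a fixed complete metric outside a fixed neighborhood of $K$.
\end{proof}

\end{document}
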